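\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{prop}[lemma]{Proposition}
\renewcommand{\labelenumi}{(\roman{enumi})}
\begin{document}
\title{The theorems of Morozov and Borel--Tits for group schemes}
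\author{Claude}
\date{Autonomous unpublished manuscript}
\pagestyle{plain}

\begin{abstract}
Let $G$ be a connected reductive group over an arbitrary field of characteristic $p>0$, where $p$ is not a torsion prime for $G$. We prove that every unipotent subgroup scheme $U$ of $G$ lies in the unipotent radical of a parabolic subgroup which is defined over the ground field and contains the scheme-theoretic normaliser of $U$. The hypothesis on $p$ is best possible. Taking $U$ of height one gives Morozov's theorem on maximal subalgebras over any field. The proof rests on a fixed point theorem for non-reduced group schemes and does not use the classification of simple Lie algebras. It also gives information in characteristics $2$ and $3$: in the simple exceptional Lie algebras, the non-parabolic maximal subalgebras with nonzero radical are centralisers of toral elements or arise from one of nine nilpotent orbits.
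\end{abstract}
\maketitle

\section{Introduction}

Let $\Bbbk$ be any field of characteristic $p>0$, let $G$ be a connected reductive $\Bbbk$-group, and put $\g=\Lie(G)$. Recall that the \emph{torsion primes} for $G$ are the primes dividing the order of the fundamental group of its derived subgroup, together with $2$ if the root system of $G$ has a component not of type ${\rm A}$ or ${\rm C}$, with $3$ if it has a component of type ${\rm E}$ or ${\rm F}$, and with $5$ if it has a component of type ${\rm E}_8$. A very good prime is never a torsion prime. Our main result is the following. In its statement neither $U$ nor its scheme-theoretic normaliser $N_G(U)$ need be reduced or connected, whereas parabolic subgroups are smooth by definition.

\begin{theorem}\label{main}
Suppose $p$ is not a torsion prime for $G$, and let $U$ be a unipotent closed $\Bbbk$-subgroup scheme of $G$. Then there is a parabolic $\Bbbk$-subgroup $P$ of $G$ such that
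$$U\subseteq R_u(P)\qquad\text{and}\qquad N_G(U)\subseteq P.$$
\end{theorem}

Examples of Levy, McNinch and Testerman \cite{LMT} show that over an algebraically closed field the conclusion fails for every $G$ and every torsion prime for $G$; see (\ref{4.3}). Thus Theorem~\ref{main} characterises the non-torsion primes. For subgroup schemes of height one it gives the following.

\begin{cor}\label{lie}
Suppose $p$ is not a torsion prime for $G$.
\begin{enumerate}
\item Let $\h$ be a subalgebra of $\g$ and $\n$ an ideal of $\h$ consisting of nilpotent elements of $\g$. Then $\h\subseteq\Lie(P)$ and $\n\subseteq\Lie(R_u(P))$ for some parabolic $\Bbbk$-subgroup $P$.
\item Suppose $\z(\g)=0$, and let $M$ be a maximal subalgebra of $\g$ with $\rad(M)\ne0$. Then $M$ is the Lie algebra of a maximal parabolic $\Bbbk$-subgroup or the centraliser of a semisimple element of $\g$.
\end{enumerate}
\end{cor}

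These statements go back to Morozov's work on complex Lie algebras, which has been carried over to prime characteristic along two separate lines. The first concerns smooth groups. Weisfeiler \cite{W} and Borel--Tits \cite{BT} proved the analogue of Theorem~\ref{main} for smooth $U$ and reduced normalisers over perfect fields. Tits \cite{Tits} showed that over any field of non-torsion characteristic a unipotent subgroup of $G(\Bbbk)$ lies in the unipotent radical of a parabolic $\Bbbk$-subgroup.

The second line concerns Lie algebras over algebraically closed fields. Premet \cite{P17} proved Corollary~\ref{lie}(ii) for $G$ simple and $p$ very good, where only parabolic subalgebras occur. His proof uses Weisfeiler filtrations and the classification of simple Lie algebras in characteristic $p>3$. Premet and Stewart \cite{PS} went on to classify all maximal subalgebras of exceptional Lie algebras in good characteristic, and deduced Corollary~\ref{lie}(i) under the standard hypotheses. The case $\h=\n$ is treated in \cite{LMT}. Case-free approaches through saturation are due to Balaji--Deligne--Parameswaran \cite{BDP}, for large $p$, and to Jeannin \cite{Jea}, whose version of Morozov's theorem for $p$ at most the Coxeter number carries a saturation hypothesis on the normaliser.

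The first line controls the reduced part of $N_G(U)$ and the second controls its Lie algebra. A group scheme is not determined by these, and the parabolic subgroup constructed by Borel and Tits need not contain $N_G(U)$, even when $U$ is smooth; see (\ref{4.3}).

For classical groups Theorem~\ref{main} can be read off from the natural module, as is done for Lie algebras in \cite[\S\,7]{HS}. The difficulty lies in types ${\rm F}_4$, ${\rm E}_6$, ${\rm E}_7$ and ${\rm E}_8$. Our substitute for the natural module is a fixed point theorem valid in all characteristics (Theorem~\ref{fixed}): a group scheme which preserves a smooth unstable family of parabolic subgroups lies in a proper parabolic subgroup. We apply it to the optimal parabolic subgroups of the generic elements of an abelian subalgebra. The fixed point is a Harder--Narasimhan filtration of the kind introduced by Faltings and W\"ustholz \cite{FW}. We show that it comes from $G$ by convex projection, a method used by Cornut \cite{Cor} for tensor product theorems. The key step is that this filtration is preserved by infinitesimal symmetries of the family.

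In \cite{P17} Premet gave counterexamples to Morozov's theorem in bad characteristic and asked for all of them. Purslow \cite{Pur} found many more by computer for $p=2,3$, mostly starting from nilpotent elements with non-smooth centralisers. Since our method needs no classification of simple Lie algebras, it applies in these characteristics, and it shows that such elements must be involved.

\begin{theorem}\label{bad}
Suppose $\Bbbk$ is algebraically closed, $G$ is simple of exceptional type, and $\g$ is a simple Lie algebra. Let $M$ be a maximal subalgebra of $\g$ with $\rad(M)\ne0$. Then one of the following holds:
\begin{enumerate}
\item $M=\Lie(P)$ for a maximal parabolic subgroup $P$;
\item $M$ is the centraliser of a toral element $t$, and the group $G_t^\circ$ is semisimple;
\item $M$ is the normaliser of an abelian subalgebra $A$ with $A^{[p]}=0$ whose generic element $e$ lies in one of the following nine orbits.
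\end{enumerate}
$$\begin{array}{c|c|c|c|c}
p&G&\text{orbit of }e&\dim G_e&\dim\g_e\\ \hline
2&{\rm G}_2&\widetilde{\rm A}_1&6&8\\
2&{\rm E}_6&3{\rm A}_1&38&40\\
2&{\rm E}_8&3{\rm A}_1&136&138\\
2&{\rm E}_8&4{\rm A}_1&120&128\\
3&{\rm F}_4&\widetilde{\rm A}_2+{\rm A}_1&16&18\\
3&{\rm E}_7&2{\rm A}_2+{\rm A}_1&43&45\\
3&{\rm E}_8&2{\rm A}_2+{\rm A}_1&86&88\\
3&{\rm E}_8&2{\rm A}_2+2{\rm A}_1&80&84\\
5&{\rm E}_8&{\rm A}_4+{\rm A}_3&48&50
\end{array}$$
\end{theorem}

We do not determine the conjugacy classes occurring in case (iii).

\section{Notation and preliminary results}

\subsection{}\label{2.1}
All group schemes are affine and of finite type. Normalisers, stabilisers, images and preimages are taken in the sense of schemes. In particular, the stabiliser $G_e$ of $e\in\g$ has Lie algebra $\g_e$, the centraliser of $e$ in $\g$. A group scheme is \emph{unipotent} if each of its nonzero modules has a nonzero fixed vector. We call a construction \emph{natural} if it commutes with all isomorphisms of the data, including those which are semilinear for an automorphism of $\Bbbk$.

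Until the end of (\ref{3.7}) we assume that $\Bbbk$ is separably closed, and we write $K$ for its algebraic closure. Then all $\Bbbk$-tori are split, and the $\Bbbk$-points of a smooth $\Bbbk$-scheme are Zariski dense. Until the end of (\ref{3.6}) the group $G$ is semisimple. No condition on $p$ is imposed unless it is stated.

\subsection{}\label{2.2}
Put $V=\g\otimes_\Bbbk K$. A \emph{filtration} of $V$ is a family of subspaces $F=(F^t)_{t\in\R}$ of the form $F^t={\rm span}\{v_i\mid f_i\ge t\}$, where $v_1,\dots,v_n$ is a basis of $V$ and $f_i\in\R$. We say that the basis \emph{splits} $F$ with \emph{weights} $f_i$. Any two filtrations are split by a common basis. Below, $c$ is any real number such that all weights under consideration exceed $-c$.

For a subspace $W\subseteq V$, let $\deg_FW$ be the sum of the weights of the filtration induced by $F$ on $W$. Thus
\begin{equation}\label{deg}
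\deg_FW=-c\dim W+\int_{-c}^\infty\dim(F^t\cap W)\,dt.
\end{equation}
If one basis splits $F$ and $Z$, with weights $f_i$ and $z_i$, we put $\la F,Z\ra=\sum_if_iz_i$ and $\|Z\|^2=\sum_iz_i^2$. Then
\begin{align}
\la F,Z\ra&=-c\deg_FV+\int_{-c}^\infty\deg_FZ^t\,dt,\label{pair}\\
\tfrac12\|Z\|^2&=\tfrac12c^2n+\int_{-c}^\infty t\dim Z^t\,dt.\label{norm}
\end{align}
So the pairing is independent of the basis. It is symmetric and $\GL(V)$-invariant.

\begin{lemma}\label{concave}
Fix a basis of $V$, and for $z\in\R^n$ let $Z(z)$ be the filtration which it splits with weights $z$. For any filtration $X$, the function $z\mapsto\la X,Z(z)\ra$ is continuous, positively homogeneous and superadditive. Only finitely many such functions arise as $X$ runs over a $\GL(V)$-orbit.
\end{lemma}

\begin{proof}
Let $W$ be an $r$-dimensional subspace with Pl\"ucker coordinates $p_I(W)$. Choose a basis $w_1,\dots,w_r$ of $W$ splitting the filtration induced by $Z(z)$. The components of lowest weight of the $w_j$ are linearly independent, so their exterior product is the component of lowest weight of $w_1\wedge\dots\wedge w_r$. Hence
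$$\deg_{Z(z)}W=\min\Big\{\sum_{i\in I}z_i\ \Big|\ p_I(W)\ne0\Big\}.$$
Now apply (\ref{pair}) to $\la Z(z),X\ra$.
\end{proof}

\subsection{}\label{2.3}
Let $T$ be a maximal $\Bbbk$-torus of $G$ and $\lambda\in X_*(T)\otimes\R$. Giving weight $\la\chi,\lambda\ra$ to the $\chi$-weight space of $V$ defines a filtration $F_\lambda$. Let $\B$ be the set of all $F_\lambda$, for all such $T$ and $\lambda$. We need two standard facts.

(a) \emph{The stabiliser of $F_\lambda$ in $G$ is the parabolic $\Bbbk$-subgroup $P(\lambda)$ whose roots are those $\alpha$ with $\la\alpha,\lambda\ra\ge0$. It is proper if $\lambda\ne0$.}

Indeed, we may replace $\lambda$ by an integral cocharacter defining the same flag. The dynamic description of $P(\lambda)$ is compatible with closed embeddings \cite[\S\,2.1]{CGP}, and the kernel of $\Ad$ is the scheme-theoretic centre of $G$, which lies in $T$.

(b) \emph{Any two elements of $\B$ have the form $F_\lambda$, $F_\mu$ for one maximal $\Bbbk$-torus.}

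This holds because two parabolic $\Bbbk$-subgroups contain a common maximal $\Bbbk$-torus \cite[20.7]{Borel}, and the maximal $\Bbbk$-tori of $P(\lambda)$ are conjugate under $P(\lambda)(\Bbbk)$.

For a parabolic subgroup $P$ of $G_K$, put $F_P=F_\lambda$, where $\lambda$ is the sum of the coroots attached to the roots of $R_u(P)$ for any maximal torus of $P$. The terms of $F_P$ of weight $\ge0$ and $>0$ are $\Lie(P)$ and $\Lie(R_u(P))$. If $P$ is defined over $\Bbbk$, then $F_P\in\B$.

The next lemma describes the nearest point projection onto $\B$; compare \cite{Cor}.

\begin{lemma}\label{proj}
For any filtration $X$ of $V$ there is $Z\in\B$ such that $\la X,Z\ra=\|Z\|^2$ and $\la F,Z\ra\ge\la F,X\ra$ for all $F\in\B$.
\end{lemma}

\begin{proof}
Consider the function $\psi(Z)=\la X,Z\ra-\frac12\|Z\|^2$ on $\B$. For a fixed $T$, every element of $\B$ is $gF_\lambda$ with $g\in G(\Bbbk)$ and $\lambda\in X_*(T)\otimes\R$. By Lemma~\ref{concave} there are only finitely many functions $\lambda\mapsto\psi(gF_\lambda)$. Each is continuous and tends to $-\infty$ at infinity. So $\psi$ attains its maximum at some $Z\in\B$.

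Given $F\in\B$, write $Z=F_\lambda$ and $F=F_\mu$ as in (b). The function $s\mapsto\psi(F_{s\lambda})$ on $\R_{>0}$ has a maximum at $s=1$, which gives $\la X,Z\ra=\|Z\|^2$. By superadditivity, for all $s>0$ we have
$$0\ge\psi(F_{\lambda+s\mu})-\psi(F_\lambda)\ge s\big(\la X,F\ra-\la Z,F\ra\big)-\tfrac12s^2\|F\|^2.$$
Divide by $s$ and let $s\to0$.
\end{proof}

\subsection{}\label{2.4}
Suppose $G$ is simple. In every characteristic $G(K)$ has finitely many nilpotent orbits in $V$; see \cite[2.8]{Jan}. To a nonzero nilpotent $e\in V$ the Kempf--Rousseau theory \cite{Kem} attaches in a natural way its optimal parabolic subgroup $P(e)\subset G_K$. It satisfies $e\in\Lie(R_u(P(e)))$ and $P((\Ad g)e)=gP(e)g^{-1}$ for $g\in G(K)$. In particular, $G_e(K)\subseteq P(e)$.

\begin{lemma}\label{kempf}
Let $e\in\g$ be nonzero and nilpotent. Suppose either that $p$ is very good for $G$, or that $\Bbbk=K$ and $G_e$ is smooth. Then $P(e)$ is defined over $\Bbbk$ and contains $G_e$.
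\end{lemma}

\begin{proof}
In very good characteristic $G_e$ is smooth \cite[I.5]{SS}. So $G_e\subseteq P(e)$ in both cases.

Suppose $p$ is very good. By \cite[Theorem~2.3]{P03} there is a cocharacter $\lambda$ of $G_K$ such that $P(e)=P(\lambda)$ and the $P(\lambda)$-orbit of $e$ is open in $F_\lambda^2$. Some conjugate $\lambda'$ of $\lambda$ takes values in a maximal $\Bbbk$-torus, and hence is defined over $\Bbbk$. The open $P(\lambda')$-orbit in $F_{\lambda'}^2$ contains a $\Bbbk$-point $e'$, and $P(e')=P(\lambda')$ is defined over $\Bbbk$. The transporter from $e'$ to $e$ is a torsor under the smooth group $G_e$, so it has a $\Bbbk$-point. Hence $P(e)$ is defined over $\Bbbk$.
\end{proof}

\section{Proof of the main theorem}

\subsection{}\label{3.1}
Let $Y$ be a smooth irreducible $\Bbbk$-variety and $\pi\colon Y\to G/P$ a morphism, where $P$ is a parabolic $\Bbbk$-subgroup. We regard $G/P$ as the variety of conjugates of $P$ and write $F_y=F_{\pi(y)}$ for $y\in Y(K)$. Call $\pi$ \emph{unstable} if there is a subspace $W\subseteq V$ with $\deg_{F_y}W>0$ for all $y\in Y(K)$.

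\begin{theorem}\label{fixed}
To every unstable $\pi\colon Y\to G/P$ one can attach in a natural way a proper parabolic $\Bbbk$-subgroup $Q$ of $G$ with the following property. If a subgroup scheme $H\subseteq G$ acts on $Y$ so that $\pi$ is equivariant, then $H\subseteq Q$.
\end{theorem}

The proof occupies (\ref{3.1})--(\ref{3.3}). For a subspace $W\subseteq V$, let $Y_W$ be the dense open subset of $Y_K$ on which all the numbers $\dim(F_y^t\cap W)$ are minimal. Put
$$d(W)=\min_{y\in Y(K)}\deg_{F_y}W.$$
By (\ref{deg}) the minimum is attained on $Y_W$, and $d$ takes finitely many values. Evaluating (\ref{deg}) at a point which is generic for all four subspaces gives
\begin{equation}\label{super}
d(W+W')+d(W\cap W')\ge d(W)+d(W').
\end{equation}

For $t\in\R$, call $W$ \emph{$t$-extremal} if it maximises $d(W)-t\dim W$. By (\ref{super}), a sum of $t$-extremal subspaces is $t$-extremal. Let $X^t$ be the largest one. Then $X^t=V$ for $t\ll0$ and $X^t=0$ for $t\gg0$.

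Suppose $W$ is $t$-extremal and $W'$ is $t'$-extremal, where $t'<t$. Put $\delta=\dim W/(W\cap W')$. Then
$$t\delta\le d(W)-d(W\cap W')\le d(W+W')-d(W')\le t'\delta,$$
so $\delta=0$ and $W\subseteq W'$. In particular $X^t$ decreases with $t$. For $t'$ slightly smaller than $t$ the subspace $X^{t'}$ is independent of $t'$. It is $t$-extremal by continuity, and so equals $X^t$. Thus $X=(X^t)$ is a filtration.

Every term $W$ of $X$ equals $X^t$ for all $t$ in some open interval. For such $t$, any $t$-extremal subspace lies between $X^{t+\eta}$ and $X^{t-\eta}$ for all $\eta>0$, and hence equals $W$. Therefore
\begin{equation}\label{unique}
\text{each term of $X$ is the only $t$-extremal subspace, for some $t$.}
\end{equation}
Finally, since $\pi$ is unstable, $d(W)>0$ for some $W$. So $X^t\ne0$ for small $t>0$, that is, $X$ has a positive weight.

\subsection{}\label{3.2}
We claim that $X\in\B$. For any filtration $Z$ of $V$ put
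$$\Phi(Z)=\min_{y\in Y(K)}\la F_y,Z\ra-\tfrac12\|Z\|^2.$$
By (\ref{pair}) the minimum is attained on the dense open set $\bigcap_tY_{Z^t}$. Together with (\ref{norm}) this gives
$$\Phi(Z)=-c\,d(V)-\tfrac12c^2n+\int_{-c}^\infty\big(d(Z^t)-t\dim Z^t\big)\,dt.$$
Hence $\Phi(Z)\le\Phi(X)$ for all $Z$.

Now take $Z\in\B$ as in Lemma~\ref{proj}. As $Y(\Bbbk)$ is dense, the minimum of $\la F_y,Z\ra$ is attained at some $y\in Y(\Bbbk)$. Then $F_y\in\B$, so
$$\Phi(Z)=\la F_y,Z\ra-\tfrac12\|Z\|^2\ge\la F_y,X\ra-\tfrac12\|Z\|^2\ge\Phi(X)+\tfrac12\big(\|X\|^2-\|Z\|^2\big).$$
Thus $\|X\|^2\le\|Z\|^2$. Choose a basis splitting $X$ and $Z$, with weights $x_i$ and $z_i$. Since $\la X,Z\ra=\|Z\|^2$, we have $\sum_i(x_i-z_i)^2=\|X\|^2-\|Z\|^2\le0$. So $X=Z\in\B$.

By (\ref{2.3})(a), the stabiliser $Q$ of $X$ is a proper parabolic $\Bbbk$-subgroup. Its construction involved no choices.

\subsection{}\label{3.3}
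It remains to show that $H$ stabilises each term $W$ of $X$. For this we may assume that $\Bbbk=K$.

The group $H(K)$ preserves $d$. So it fixes $W$ and preserves $Y_W$. Hence the orbit $\Omega=H/{\rm Stab}_H(W)$ is a subscheme of the Grassmannian of $V$ supported at the single point $W$. It suffices to show that its tangent space is zero.

Let $\varphi\in\Hom(W,V/W)$ be a tangent vector to $\Omega$. The corresponding point over the dual numbers $K[\eps]$ is the submodule
$$W_\eps=\{w+\eps v\mid w\in W,\ v+W=\varphi(w)\}$$
of $V[\eps]$. As $H\to\Omega$ is faithfully flat, there are a faithfully flat $K[\eps]$-algebra $R$ and $h\in H(R)$ such that $h(W\otimes R)=W_\eps\otimes_{K[\eps]}R$.

Fix $s\in\R$. The spaces $F_y^s$ form an $H$-equivariant subbundle $\mathcal F$ of the trivial bundle with fibre $V$ on $Y$. On $Y_W$ the map from $\mathcal F$ to the trivial bundle with fibre $V/W$ has constant rank. \emph{Since $Y_W$ is reduced}, its cokernel $\mathcal C$ is locally free.

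Let $y\in Y_W(K)$. The orbit map $H\to Y$ of $y$ factors through the open subscheme $Y_W$, because it does so on $K$-points. Hence $h^{-1}y\in Y_W(R)$. The pull-back of $\mathcal C$ along this $R$-point is a flat $R$-module, and $h$ maps it isomorphically onto
$$(V\otimes R)\big/\big(F_y^s\otimes R+h(W\otimes R)\big)=C\otimes_{K[\eps]}R,\quad\text{where}\quad C=V[\eps]\big/\big(F_y^s[\eps]+W_\eps\big).$$
By faithful flatness $C$ is flat over $K[\eps]$. This means that the kernel of $\eps$ on $C$ is $\eps C$.

Let $w\in F_y^s\cap W$, and let $v\in V$ represent $\varphi(w)$. Then $\eps v=(w+\eps v)-w$ vanishes in $C$. So the image of $v$ lies in $\eps C$, that is, $v\in F_y^s+W$. We have proved that
\begin{equation}\label{filtered}
\varphi(F_y^s\cap W)\subseteq(F_y^s+W)/W\qquad\quad(s\in\R,\ y\in Y_W(K)).
\end{equation}

Put $W'=\ker\varphi$ and write ${\rm Im}\,\varphi=W''/W$. Then $\dim W'+\dim W''=2\dim W$. By (\ref{filtered}), $\varphi$ embeds $(F_y^s\cap W)/(F_y^s\cap W')$ into $(F_y^s\cap W'')/(F_y^s\cap W)$, so
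$$\dim(F_y^s\cap W')+\dim(F_y^s\cap W'')\ge2\dim(F_y^s\cap W).$$
Taking $y$ in $Y_W\cap Y_{W'}\cap Y_{W''}$ and using (\ref{deg}), we get $d(W')+d(W'')\ge2d(W)$. So whenever $W$ is $t$-extremal, $W'$ and $W''$ are $t$-extremal too. By (\ref{unique}) this forces $W'=W$, that is, $\varphi=0$. Theorem~\ref{fixed} is proved.\qed

\subsection{}\label{3.4}
Let $G$ be simple, and let $A\ne0$ be an abelian subalgebra of $\g$ spanned by nilpotent elements. Then $A\otimes K$ consists of nilpotent elements, and a unique nilpotent orbit $\OO$ meets it in a dense open subset. We call the elements of that subset \emph{generic}.

\begin{prop}\label{abelian}
Suppose either that $p$ is very good for $G$, or that $\Bbbk=K$ and the generic elements of $A$ have smooth stabilisers. Then $N_G(A)$ lies in a proper parabolic $\Bbbk$-subgroup naturally attached to $A$.
\end{prop}

\begin{proof}
Let $Y$ be the open subscheme of generic elements of $A$. It is smooth, irreducible and $N_G(A)$-stable. Pick $e\in Y(\Bbbk)$. By Lemma~\ref{kempf} we have a $G$-equivariant $\Bbbk$-morphism
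$$\OO\cong G/G_e\longrightarrow G/P(e),\qquad y\longmapsto P(y).$$
Let $\pi$ be its restriction to $Y$. For $y\in Y(K)$ we have
$$A\otimes K\subseteq\Lie(G_y)\subseteq\Lie(P(y)),\qquad y\in(A\otimes K)\cap\Lie(R_u(P(y))).$$
So all weights of $F_y$ on $A\otimes K$ are non-negative and at least one is positive. Thus $\pi$ is unstable, and Theorem~\ref{fixed} applies with $H=N_G(A)$.
\end{proof}

\subsection{}\label{3.5}
In the next three subsections we prove the following weak form of Theorem~\ref{main}.

\begin{prop}\label{weak}
Let $G$ be reductive over the separably closed field $\Bbbk$, with $p$ not a torsion prime for $G$. To every unipotent subgroup scheme $U\ne1$ one can attach in a natural way a proper parabolic $\Bbbk$-subgroup $Q(G,U)$ containing $N=N_G(U)$.
\end{prop}

We begin with $G$ simple and simply connected. Suppose first that $G$ is not of type ${\rm A}$ or ${\rm C}$, and not of type ${\rm G}_2$ with $p=3$. Then $p$ is very good. By Proposition~\ref{abelian} it suffices to construct, naturally, a nonzero $N$-stable abelian subalgebra $A$ spanned by nilpotent elements.

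If $\Lie(U)\ne0$, let $A$ be the centre of the nilpotent Lie algebra $\Lie(U)$. It is $N$-stable because forming the centre commutes with extension of scalars to any $\Bbbk$-algebra.

If $\Lie(U)=0$, then $U$ is a finite $p$-subgroup of $G(\Bbbk)$, and its centre $Z(U)$ is nontrivial. There is a Springer isomorphism defined over $\Bbbk$, that is, a $G$-equivariant $\Bbbk$-isomorphism from the unipotent variety of $G$ to the nilpotent variety of $\g$; see \cite{Spr} and \cite[\S\,3]{MT}. Let $A$ be the span of all $\sigma(u)$, where $u\in Z(U)$ and $\sigma$ runs over all such isomorphisms. Then $A\ne0$. Since $N$ acts on $U$ through a constant finite group, it permutes the $\sigma(u)$ and stabilises $A$.

Let $u,u'\in Z(U)$, and let $\sigma,\sigma'$ be Springer isomorphisms. Then $u'$ fixes $\sigma(u)$, so $\sigma(u)$ lies in the Lie algebra of the centraliser of $u'$. That centraliser equals $G_{\sigma'(u')}$. Hence $[\sigma(u),\sigma'(u')]=0$, and $A$ is abelian.

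\subsection{}\label{3.6}
Suppose $G=\SL(E)$ or $\Sp(E)$, with $p$ arbitrary. Let $E'\subseteq E$ be the annihilator of $(E^*)^U$. Both $E^U$ and $E'$ are $N$-stable. As $U\ne1$ we have $E'\ne0$, and hence $E^U\cap E'\ne0$. Dually, $E^U+E'\ne E$. Let $Q(G,U)$ be the stabiliser of the flag
$$E^U\cap E'\subseteq E^U+E'.$$
For $\Sp(E)$ each of these two spaces is the orthogonal of the other. So $Q(G,U)$ is a proper parabolic subgroup in both cases. It does not change when $E$ is replaced by $E^*$, so it is natural.

Now suppose $p=3$ and $G$ is the automorphism group of the split octonion algebra $\mathbb O$. Then $B=\mathbb O^U$ is a proper unital subalgebra. Its orthogonal $B^\perp$ is a nonzero $U$-stable $B$-bimodule. So $I=B\cap B^\perp$ is a nonzero $N$-stable subalgebra. It is totally isotropic in the $7$-dimensional space $1^\perp$. Hence $\dim I\le3$, and $x^2=0$ for all $x\in I$.

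If $I^2=0$, put $E=I$. Otherwise take $x,y\in I$ with $z=xy\ne0$. By alternativity $xz=zy=0$, and it follows that $x,y,z$ are linearly independent. So $I^2=\Bbbk z$, and we put $E=I^2$. In both cases $E$ is a nonzero $N$-stable subspace with $E^2=0$. Let $Q(G,U)$ be its stabiliser.

Such a subspace has dimension $1$ or $2$. Over $K$ its reduced stabiliser is a maximal parabolic subgroup $P$, and $R_u(P)$ acts trivially on it; see \cite{Asch}. We must check that the stabiliser is smooth. The weights of a maximal torus of $P$ on $E$ are short roots whose sum is the fundamental weight attached to $P$. So for any root $\beta$ of $R_u(P)$ there is a weight vector $v\in E$ whose weight $\mu$ satisfies $\la\mu,\beta^\vee\ra\in\{1,2\}$. Then $e_\beta e_{-\beta}v=\la\mu,\beta^\vee\ra v\ne0$, whereas $e_\beta E=0$. Hence $e_{-\beta}$ does not stabilise $E$. The Lie algebra of the stabiliser is therefore $\Lie(P)$, as required.

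\subsection{}\label{3.7}
Now let $G$ be reductive. As $U$ has no nontrivial homomorphism to a torus, it lies in the derived subgroup of $G$. Let $\widetilde G=\prod_iG_i$ be the simply connected cover of the latter, with simple factors $G_i$. By hypothesis the kernel $D$ of the covering is a constant group of order prime to $p$.

Let $\widehat U$ be the preimage of $U$ in $\widetilde G$. Then $\widehat U(K)$ is a nilpotent torsion group, so it is the direct product of $D$ and the subgroup of its unipotent elements. The latter is closed and has finite index, so it defines an open subgroup scheme $\widetilde U$ of $\widehat U$. This maps isomorphically onto $U$.

The group $G$ acts on $\widetilde G$ through its adjoint group $\prod_iG_i^{\rm ad}$. Under this action $N$ preserves $\widehat U$. It preserves the open subscheme $\widetilde U$, because $N(K)$ does. So it also preserves the image $U_i$ of $\widetilde U$ in each $G_i$.

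Put $Q_i=Q(G_i,U_i)$ if $U_i\ne1$, and $Q_i=G_i$ otherwise. Since $G_i\to G_i^{\rm ad}$ is faithfully flat, the stabiliser of $U_i$ in $G_i^{\rm ad}$ is the image of $N_{G_i}(U_i)$. It therefore lies in the image $\overline Q_i$ of $Q_i$. We take for $Q(G,U)$ the preimage of $\prod_i\overline Q_i$ in $G$. It is proper because some $U_i$ is nontrivial. This proves Proposition~\ref{weak}.\qed

\subsection{}\label{3.8}
We can now prove Theorem~\ref{main}. Suppose first that $\Bbbk$ is separably closed. We define a natural parabolic subgroup $P(G,U)$ with the required properties by induction on $\dim G$. If $U=1$, put $P(G,U)=G$.

Otherwise let $Q=Q(G,U)$, so that $U\subseteq N_G(U)\subseteq Q$. Put $L=Q/R_u(Q)$. The Dynkin diagram of $L$ is a subdiagram of that of $G$. The coroot lattice of $L$ is a direct summand of that of $G$, so the fundamental group of the derived subgroup of $L$ embeds into that of the derived subgroup of $G$. Hence $p$ is not a torsion prime for $L$.

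Let $\overline U$ be the image of $U$ in $L$, and let $P(G,U)$ be the preimage of $P(L,\overline U)$ in $Q$. It contains $N_G(U)$, because the image of $N_G(U)$ in $L$ normalises $\overline U$. Its unipotent radical is the preimage of $R_u(P(L,\overline U))$, and so contains $U$.

For arbitrary $\Bbbk$, apply this construction over a separable closure. By naturality the resulting parabolic subgroup is stable under the Galois group, so it is defined over $\Bbbk$. Theorem~\ref{main} is proved.\qed

\subsection{}\label{3.9}
Finally we deduce Corollary~\ref{lie}. Let $\h$ and $\n$ be as in (i), and let $\n_p$ be the $p$-closure of $\n$ in $\g$. By Engel's theorem $\n$, and hence $\n_p$, is strictly triangular in a faithful representation of $G$. So the subgroup scheme $U$ of height $\le1$ with Lie algebra $\n_p$ is unipotent, and $N_G(U)=N_G(\n_p)$; see \cite[II, \S\,7]{DG}. As $[\h,\n_p]\subseteq\n$, we have $\h\subseteq\Lie(N_G(U))$. Now (i) follows from Theorem~\ref{main}.

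For (ii), let $A$ be a nonzero abelian ideal of $M$. If $A$ consists of nilpotent elements, then $M=\Lie(P)$ by (i), and $P$ is maximal because $M$ is. Otherwise there are $x\in A$ and $r\ge1$ such that $t=x^{[p]^r}$ is nonzero and semisimple. As $(\ad x)^2M=0$, we get $M\subseteq\g_t\ne\g$. So $M=\g_t$.\qed

\section{Further remarks and observations}

\subsection{Morozov's theorem in bad characteristic}\label{4.1}
We prove Theorem~\ref{bad}. The subalgebra $M$ is an ideal of its $p$-closure and $\g$ is simple, so $M$ is restricted. Hence so is its centre $\z(M)$.

If $\z(M)$ contains a non-nilpotent element, it contains a nonzero toral element $t$, and $M=\g_t$. The reductive group $G_t^\circ$ is semisimple, since otherwise $M$ would lie in a proper Levi subalgebra. This is case (ii).

Suppose $\z(M)$ consists of nilpotent elements. Then $M$ has a nonzero abelian ideal $A$ with $A^{[p]}=0$. Indeed, if $\z(M)\ne0$ we take a suitable line in $\z(M)$. If $\z(M)=0$, any nonzero abelian ideal will do, since $A^{[p]}\subseteq\z(M)$. By maximality $M=\Lie(N_G(A))$.

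Let $e$ be a generic element of $A$. If $G_e$ is smooth, Proposition~\ref{abelian} shows that we are in case (i). Otherwise
\begin{equation}\label{nonsmooth}
e^{[p]}=0\qquad\text{and}\qquad\dim\g_e>\dim G_e.
\end{equation}
Then $p$ is bad for $G$. As $\g$ is simple, $G$ has type ${\rm G}_2$, ${\rm E}_6$ or ${\rm E}_8$ with $p=2$, type ${\rm F}_4$, ${\rm E}_7$ or ${\rm E}_8$ with $p=3$, or type ${\rm E}_8$ with $p=5$.

The Jordan blocks of $\ad e$ are tabulated in \cite{UGA}, with corrections in \cite{Ste}, and the dimensions of the groups $G_e$ are tabulated in \cite[Ch.~22]{LS}. The orbits satisfying (\ref{nonsmooth}) are the nine listed in the theorem; for $p=5$ this comparison is made in \cite[4.2]{P17}. So we are in case (iii).\qed

For $p\le3$ the values of $\dim\g_e$ can be checked by hand. By \cite{UGA}, in these cases an element with $e^{[p]}=0$ is regular in a Levi subalgebra whose components have type ${\rm A}_j$ with $j<p$. The restriction of the tilting module $\g$ to the corresponding principal $\SL_2$ is again tilting. Its weight spaces $\g(i)$ have the same dimensions as in characteristic zero, and vanish for $i>2p-1$. On an indecomposable tilting module of highest weight at most $2p-2$, the number of Jordan blocks of $e$ equals the number of Weyl factors. In highest weight $2p-1$ there are two blocks and one Weyl factor. Hence
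$$\dim\g_e=\dim\g(0)+\dim\g(1)+\dim\g(2p-1)=\dim G_e+\dim\g(2p-1).$$
So the orbits in the table with $p\le3$ are exactly those with $e^{[p]}=0$ and height $2p-1$.

\subsection{Consequences for subgroup schemes}\label{4.2}
Theorem~\ref{main} carries the usual consequences of the Borel--Tits theorem over to group schemes. Part (i) below is a Sylow theorem, and parts (ii) and (iv) are the two classical forms of Morozov's theorem. A subgroup scheme is \emph{$G$-completely reducible} if, whenever it lies in a parabolic $\Bbbk$-subgroup, it lies in a Levi $\Bbbk$-subgroup of that parabolic subgroup.

\begin{cor}
Suppose $p$ is not a torsion prime for $G$.
\begin{enumerate}
\item Every unipotent subgroup scheme of $G$ is $G(\Bbbk)$-conjugate to a subgroup scheme of the unipotent radical of a fixed minimal parabolic $\Bbbk$-subgroup.
\item Suppose $U$ is unipotent and contains every unipotent normal subgroup scheme of $N_G(U)$. Then $N_G(U)$ is parabolic with unipotent radical $U$. In particular, both are smooth and connected.
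\item A $G$-completely reducible subgroup scheme has no nontrivial unipotent normal subgroup scheme.
\item Suppose $\Bbbk$ is algebraically closed, $G$ is simple and $p$ is very good. If $H\subseteq G$ has a nontrivial connected solvable normal subgroup scheme, then $H$ lies in a proper parabolic subgroup or normalises a proper Levi subgroup.
\end{enumerate}
\end{cor}

\begin{proof}
Part (i) follows from Theorem~\ref{main} and the conjugacy of minimal parabolic $\Bbbk$-subgroups \cite[20.9]{Borel}.

In (ii), take $P$ as in Theorem~\ref{main}. Then $N_G(U)\cap R_u(P)$ is unipotent and normal in $N_G(U)$, so it equals $U$. A proper subgroup scheme of a nilpotent group scheme is never self-normalising. Hence $U=R_u(P)$, and $N_G(U)=P$.

In (iii), a unipotent normal subgroup scheme lies both in $R_u(P)$ and in a Levi subgroup of $P$, so it is trivial.

In (iv), let $A$ be the last nonzero term in the derived series of the Lie algebra of the normal subgroup scheme. It is abelian and $H$-stable. If it consists of nilpotent elements, apply Proposition~\ref{abelian}. Otherwise $\mathfrak t=A^{[p]^r}$ is a nonzero toral subalgebra for $r\gg0$. It is $H$-stable, because the $p$-map is $p$-linear on $A\otimes R$ for every $\Bbbk$-algebra $R$. So $H$ normalises the connected centraliser of $\mathfrak t$, which is a proper Levi subgroup.
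\end{proof}

\subsection{Counterexamples}\label{4.3}
Let $\Bbbk$ be algebraically closed. If $p$ is a torsion prime for $G$, then by \cite{LMT} the Lie algebra of the derived subgroup of $G$ has a subalgebra $\n$ which consists of nilpotent elements and lies in no Borel subalgebra. The unipotent subgroup scheme attached to $\n$ in (\ref{3.9}) then lies in the unipotent radical of no parabolic subgroup. So the hypothesis of Theorem~\ref{main} cannot be weakened for any $G$.

Lastly, we show that the classical construction does not prove Theorem~\ref{main} in any positive characteristic. Let $S=\Bbbk[x]/(x^p)$ and $G=\GL(S\oplus S)$. Let $U$ be the smooth connected group of matrices $\left(\begin{smallmatrix}1&f\\0&1\end{smallmatrix}\right)$, where $f\in S$ acts by multiplication. The reduced normaliser of $U$ is connected and solvable, and contains a regular unipotent element of $G$. So the procedure of \cite{BT}, which repeatedly takes reduced normalisers and their unipotent radicals, ends at a Borel subgroup. That Borel subgroup fixes the line $\Bbbk x^{p-1}\oplus0$. However, $\Lie(N_G(U))$ contains the operator acting as $d/dx$ on both copies of $S$, and this operator does not preserve the line. The parabolic subgroup constructed in (\ref{3.8}) is the stabiliser of $S\oplus0$.

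\end{document}
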